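\documentclass[reqno,12pt]{amsart}
\usepackage[body={17cm,21cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\BA}{{\mathbb A}}
\newcommand{\BG}{{\mathbb G}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\bk}{\bar{k}}
\newcommand{\Nrd}{\mathrm{Nrd}}
\newcommand{\Trd}{\mathrm{Trd}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\is}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Albert algebras and their invariants]{Cohomological invariants of degree 3 and 5: Albert algebras and torsors of type $F_4$ or $E_6$}
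\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an Albert algebra over an arbitrary field is determined up to isomorphism by its cohomological invariants $f_3$, $f_5$ and $g_3$. This answers a question of Serre. In characteristic zero, we also prove that $f_3$ and $g_3$ determine it up to isotopy. For $G$ of type $F_4$, or simply connected of inner type $E_6$ with trivial Tits algebras, we deduce that a $G$-torsor with a zero-cycle of degree one has a rational point.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Until the appendix, $k$ denotes a field of characteristic $0$, with algebraic closure $\bk$. An \emph{Albert algebra} over $k$ is a $k$-form of the Jordan algebra of hermitian $3\times 3$ matrices over the octonions. The isomorphism classes of these algebras form the set $H^1(k,F_4)$, which also classifies the $k$-groups of type $F_4$. Serre and Rost \cite{Se,Ro91} attached to an Albert algebra $J$ three invariants
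$$f_3(J)\in H^3(k,\BZ/2),\qquad f_5(J)\in H^5(k,\BZ/2),\qquad g_3(J)\in H^3(k,\BZ/3).$$
The classes $f_3$ and $g_3$ are the primary components of the Rost invariant. Serre \cite[\S 9.4]{Se} asked whether the three classes determine $J$; see \cite{Pe19} and \cite{GPR} for accounts of the problem.

When $g_3(J)=0$, a positive answer follows from work of Springer (see \cite[\S 5.8]{SV}). Parimala, Sridharan and Thakur \cite{PST} treated two Albert algebras which are already known to share a simple subalgebra of dimension $9$, and Thakur \cite{Th} and Petersson \cite{Pe04} extended their work. In general, Rost \cite{Ro02} showed that two Albert algebras with the same invariants become isomorphic over an extension of degree dividing $3$, and also over an extension of degree prime to $3$.

Here we obtain an isomorphism over the base field (Theorems \ref{isotopy} and \ref{classif}):

\begin{thm}\label{main1}
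Let $J$ and $J'$ be Albert algebras over $k$.

(1) They are isotopic if and only if $f_3(J)=f_3(J')$ and $g_3(J)=g_3(J')$.

(2) They are isomorphic if and only if $f_3(J)=f_3(J')$, $f_5(J)=f_5(J')$ and $g_3(J)=g_3(J')$.
\end{thm}

\medskip

For a connected linear $k$-group $G$ and finite extensions $k_i/k$ whose degrees have greatest common divisor $1$, Serre \cite[\S 2.4, Question 2]{Se} also asked whether the map
\begin{equation}\label{res}
H^1(k,G)\longrightarrow \prod_i H^1(k_i,G)
\end{equation}
is injective. This is known for many classical groups (\cite{BL,Bl,Bh}, and recently \cite{Sc}). For the split groups of type $F_4$ and $E_6$ the map was known to have trivial kernel (\cite{Ga,Bl}), which does not allow one to compare two nontrivial torsors. We prove (Theorem \ref{inj}):

\begin{thm}\label{main2}
Let $G$ be a $k$-group of type $F_4$, or a simply connected $k$-group of inner type $E_6$ with trivial Tits algebras. Then the map (\ref{res}) is injective. In particular, a $G$-torsor with a zero-cycle of degree $1$ is trivial.
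\end{thm}

Theorem \ref{main1} (2) and Theorem \ref{main2} remain true in every characteristic (Theorem \ref{charp}).

\medskip

Suppose that two Albert division algebras contain the same cubic field. Extending this field to a common subalgebra of dimension $9$ amounts to solving three quadratic equations and one cubic equation in $48$ variables. If the invariants agree, the theorem of \cite{PST} turns one solution into an isomorphism, and the graph of this isomorphism is a linear space of solutions of dimension $24$. This is large enough for a descent on the degree of a solution, in the manner of Springer's theorem on quadratic forms. We obtain in this way the classification up to isotopy. To pass to isomorphism, we join two isotopes by a family with constant trace form, and we show that this family extends to the whole affine line. The result of \cite{Ro02} is not used.

\medskip

For a field extension $F/k$, the subscript $F$ denotes extension of scalars. We write $\BP(W)$ for the space of lines of a vector space $W$. Subalgebras contain the unit. We use several times that a connected linear $k$-group is unirational, so that its $k$-points are Zariski dense \cite[18.2, 18.3]{Bo}.

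\section{On cubic forms and their zeros of degree prime to 3}

The first result is a variant of the descent used by Springer \cite{Sp} for quadrics and by Coray \cite{Co} for cubics.

\begin{thm}\label{descent}
Let $W$ be a $k$-vector space of dimension $2s>0$. Let $f$ be a cubic form and $q_1,\dots,q_c$ be quadratic forms on $W$, with $c\geq 0$, and let $Z\subset \BP(W)$ be their common zero locus. Assume that:

(a) the forms $q_i$ have a common nontrivial zero in $W$;

(b) for every finite extension $F/k$ of degree prime to $3$ with $Z(F)\neq\emptyset$, the forms $f$ and $q_i$ vanish on an $F$-subspace of $W_F$ of dimension $s$.

If $Z$ has a closed point of degree prime to $3$, then $Z(k)\neq\emptyset$.
\end{thm}

\begin{proof}
Let $n$ be the least degree prime to $3$ of a closed point of $Z$, and suppose that $n>1$. Write the residue field as $F=k(\theta)=k[t]/(P)$, and let $\Lambda\subset W_F$ be given by (b). Put $m=\lfloor n/2\rfloor$ and
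$$\mathcal M=\{w\in W[t]\ :\ \deg w\leq m,\ w(\theta)\in\Lambda\}.$$
Since $\dim_k(W_F/\Lambda)=sn$, we have $\dim_k\mathcal M\geq 2s(m+1)-sn$. For $w\in \mathcal M$, the polynomials $q_i(w)$ and $f(w)$ are divisible by $P$.

We claim that some nonzero $w\in\mathcal M$ satisfies $q_i(w)=0$ for all $i$. It suffices to achieve $\deg q_i(w)<n$. If $n=2m+1$, then $\dim \mathcal M\geq s$ and any nonzero $w$ will do. If $n=2m$, then $\dim\mathcal M\geq 2s$. Consider in this case the linear map $\mathcal M\to W$ given by the coefficient of $t^m$. If it is not injective, we take $w\neq 0$ in its kernel. If it is injective, it is bijective, and we take for $w$ the preimage of a vector given by (a). This proves the claim.

The greatest common divisor of the coordinates of $w$ has degree less than $n$, so it does not vanish at $\theta$. Dividing by it, we may assume that these coordinates have no common factor. Let $r\leq m$ be the degree of $w$ and $w_r$ its leading coefficient. We have $q_i(w_r)=0$ for all $i$. Since $Z(k)=\emptyset$, this forces $f(w_r)\neq 0$. Hence $f(w)=PR$, where $R$ is a nonzero polynomial of degree
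$$3r-n\leq n/2.$$
This degree is prime to $3$, so $R$ has an irreducible factor $R_1$ of degree prime to $3$. The reduction of $w$ modulo $R_1$ is nonzero, and defines a point of $Z$ over $k[t]/(R_1)$. This contradicts the minimality of $n$.
\end{proof}

\begin{rem}
For $c=0$ and without hypothesis (b), the statement is the conjecture of Cassels and Swinnerton-Dyer, proved for cubic surfaces in \cite{AS}. The role of (b) is to allow polynomials of degree $n/2$ instead of $n-1$.
\end{rem}

The point from which the descent starts will come from a count of degrees.

\begin{prop}\label{degree}
Let $N$ and $N'$ be cubic forms on finite-dimensional $k$-vector spaces $Y$ and $U$, with $\dim U=r+1$. Let $L=k(\BP(U))$, and let $u_0\in U_L$ represent the generic point of $\BP(U)$. Assume that:

(a) every closed point of the locus $N=0$ in $\BP(Y)$ has degree divisible by $3$;

(b) there is $y_0\in Y_L$ with $N(y_0)=N'(u_0)$.

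Let $h_1,\dots,h_r$ be forms on $Y\oplus U$ of degrees prime to $3$. Then the subscheme of $\BP(Y\oplus U)$ defined by $N(y)=N'(u)$ and $h_1=\dots=h_r=0$ has a closed point of degree prime to $3$.
\end{prop}

\begin{proof}
Let $S\subset\BP(Y\oplus U)$ be the closure of the image of the $L$-point $[y_0:u_0]$. It is an integral variety of dimension $r$, on which $N(y)=N'(u)$. The projection $S\setminus \BP(Y)\to\BP(U)$ is birational, hence is an isomorphism over a dense open subset.

Given $r$ forms of degrees $d_1,\dots,d_r$, there is a zero-cycle of degree $d_1\cdots d_r\deg S$ supported on their common zero locus in $S$, whatever the dimension of this locus. Its formation, up to rational equivalence, commutes with restriction to open subsets of $S$ (\cite[\S\S 2.3--2.5]{Ful}).

We first apply this to $r$ linear forms on $U$ which define a general $k$-point of $\BP(U)$. Their zero locus in $S$ is the disjoint union of $S\cap\BP(Y)$ and of one $k$-point, at which the intersection is transversal. Since $N$ vanishes on $S\cap \BP(Y)$, hypothesis (a) gives $\deg S\equiv 1 \pmod 3$. We then apply it to $h_1,\dots,h_r$, and we obtain a zero-cycle of degree prime to $3$ on the required subscheme.
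\end{proof}

\section{Albert algebras and their subalgebras}

Our general reference is \cite[Chapter IX]{KMRT}. An Albert algebra $J$ carries a cubic norm $N$, a linear trace $T$ and a quadratic adjoint map $x\mapsto x^\#$, which satisfy
\begin{equation}\label{basic}
x^2=x^\#+T(x)x-T(x^\#),\qquad N(1+tx)=1+T(x)t+T(x^\#)t^2+N(x)t^3.
\end{equation}
We put $x\times y=(x+y)^\#-x^\#-y^\#$. One has $x^\#=0$ if and only if the differential of $N$ vanishes at $x$. The \emph{trace form} is the quadratic form $T(x^2)=T(x)^2-2T(x^\#)$. The operator $U_p:x\mapsto 2p(px)-p^2x$ multiplies $N$ by $N(p)^2$.

The algebra $J$ is a \emph{division algebra} if $N$ is anisotropic. Every $x\notin k$ then generates a cubic field, on which $N$ is the field norm. Otherwise $J$ is \emph{reduced}: it contains $k\times k\times k$.

For $p\in J$ with $N(p)\neq 0$, we denote by $J\is p$ the \emph{isotope} of $J$ with unit $p$. It is an Albert algebra with the same underlying space and with norm $N/N(p)$. A subalgebra $H$ containing $p$ gives a subalgebra $H\is p$ of $J\is p$. A linear bijection between two Albert algebras, or between two forms of the Jordan algebra $M_3^+$ of $3\times 3$ matrices, is an isomorphism if and only if it preserves the norm and the unit. Thus $J\is{\lambda p}\cong J\is p$ for $\lambda\in k^\times$, and two Albert algebras are isotopic if and only if their norms are similar.

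By the work of Albert, Jacobson, Springer, Serre and Rost (see \cite[Theorem 22.4]{GMS} for (1), \cite[\S\S 5.7, 5.8]{SV} for (2), \cite[\S 40]{KMRT} for (3), and \cite{Pe19} or \cite{Th} for (4)), we have:

\begin{thm}\label{known}
(1) Two Albert algebras have isometric trace forms if and only if they have the same $f_3$ and $f_5$.

(2) Two reduced Albert algebras are isotopic if they have the same $f_3$. They are isomorphic if they have isometric trace forms.

(3) An Albert algebra $J$ is a division algebra if and only if $g_3(J)\neq 0$.

(4) Isotopic Albert algebras have the same $f_3$ and $g_3$.
\end{thm}

By (3), a division algebra remains one over every extension of degree prime to $3$.

\medskip

Let $E\subset J$ be a cubic \'etale subalgebra and $V$ its orthogonal complement for the trace form. We recall Springer's description of $J=E\oplus V$ (\cite[\S 38.A]{KMRT}). The rule $a\cdot v=-a\times v$ makes $V$ a free $E$-module of rank $8$. For $v\in V$, write $v^\#=-Q(v)+\beta(v)$ with $Q(v)\in E$ and $\beta(v)\in V$. Then $Q$ is a nondegenerate quadratic form over $E$, called the \emph{Springer form}, and
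\begin{equation}\label{springer}
\begin{aligned}
(a+v)^\#&=(a^\#-Q(v))+(\beta(v)-a\cdot v),\\
N(a+v)&=N(a)-T(aQ(v))+N(v).
\end{aligned}
\end{equation}
Over $\bk$ we may take for $E$ the diagonal matrices, so that $V=C^3$, where $C$ is the octonion algebra, with norm $n_C$ and trace $t_C$. For each cyclic permutation $(i,j,l)$ of $(1,2,3)$, we then have
\begin{equation}\label{coord}
(a\cdot v)_i=a_iv_i,\quad Q(v)_i=n_C(v_i),\quad \beta(v)_i=\overline{v_jv_l},\quad N(v)=t_C(v_1v_2v_3).
\end{equation}

By (\ref{springer}), the space $V$ is the common kernel of the differentials of $N$ at the points of $E$, and $Q$ is determined by the second derivatives of $N$ at these points. For $e\in E^\times$, we always embed $E$ in $J\is e$ by $a\mapsto ae$. Expanding $N(ae+v)/N(e)$, we see that
\begin{equation}\label{scale}
\text{the Springer form of $E\subset J\is e$ is $Q/e^\#$, on the same space $V$.}
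\end{equation}
We write $Q\simeq Q'$ if two $E$-valued forms correspond under a $k$-linear bijection.

For $v\in V$, we put
$$D(v)=N(v)^2-4N(Q(v))\in k,\qquad H(v)=E+E\cdot v+E\cdot\beta(v).$$

\begin{lem}\label{nine}
Let $v\in V$.

(1) If $D(v)\neq 0$, then $H(v)$ is a subalgebra of $J$, and it is a form of $M_3^+$.

(2) Let $J'=E\oplus V'$ be another Albert algebra containing $E$, and let $v'\in V'$. If $D(v)\neq 0$, $Q(v)=Q'(v')$ and $N(v)=N'(v')$, there is an isomorphism $H(v)\to H(v')$ which is the identity on $E$.

(3) If $J$ is a division algebra and $v\neq 0$, then $D(v)\neq 0$.
\end{lem}

\begin{proof}
Put $d=Q(v)$, $\nu=N(v)$ and $w=\beta(v)$. In the coordinates (\ref{coord}), the alternative and Moufang laws give
$$\overline{v_jw_l}=d_jv_i,\qquad \overline{w_jv_l}=d_lv_i,\qquad \overline{w_jw_l}=v_i\overline{w_i}v_i=\nu v_i-d_iw_i.$$
Hence, for $a,b\in E$,
\begin{equation}\label{table}
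\begin{aligned}
Q(a\cdot v+b\cdot w)&=a^2d+ab\nu+b^2d^\#,\\
\beta(a\cdot v+b\cdot w)&=\big((ad)\times b+\nu b^\#\big)\cdot v+\big(a^\#-b^\#d\big)\cdot w.
\end{aligned}
\end{equation}
The binary form in the first line has discriminant $D(v)$. If $D(v)\neq0$, the vectors $v,w$ are therefore independent over $E$, and $H(v)$ has dimension $9$. By (\ref{springer}) and (\ref{table}), it is stable under the adjoint map, and this map is given by formulas which depend only on $d$ and $\nu$. By (\ref{basic}), $H(v)$ is a subalgebra and (2) holds.

To finish the proof of (1), we may assume $k=\bk$. The split Albert algebra contains $M_3^+$, and we take for $E$ the diagonal matrices. A matrix $y\in M_3$ with zero diagonal has
\begin{equation}\label{matrix}
Q(y)_i=y_{jl}y_{lj},\qquad N(y)=y_{12}y_{23}y_{31}+y_{21}y_{32}y_{13}.
\end{equation}
Since $D(v)\neq 0$, the equation $z^2-\nu z+N(d)=0$ has a root $z\neq0$. Take $y_{12}=y_{23}=1$, $y_{31}=z$ and $y_{lj}=d_i/y_{jl}$. Then $Q(y)=d$ and $N(y)=\nu$, so $H(v)\cong H(y)=M_3^+$ by (2).

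For (3), we have $\nu\neq 0$. Suppose that $\nu^2=4N(d)$, and put $a=2d^\#/\nu$. Then (\ref{springer}) gives $N(a+v)=\nu/2-3\nu/2+\nu=0$, a contradiction.
\end{proof}

The forms of $M_3^+$ are the algebras $H(B,\tau)$ of symmetric elements, where $B$ is an Azumaya algebra of degree $3$ over a quadratic \'etale $k$-algebra $K$, and $\tau$ is an involution of $B$ inducing the conjugation $z\mapsto\bar z$ of $K$. Let $u\in H(B,\tau)$ and $\mu\in K^\times$ satisfy $\Nrd(u)=\mu\bar\mu$. The Tits construction $J(B,\tau,u,\mu)$ is the Albert algebra $H(B,\tau)\oplus B$, with unit $(1,0)$ and norm
\begin{equation}\label{tits}
N(h,b)=\Nrd(h)-\Trd(hbu\tau(b))+\Tr_{K/k}(\mu\,\Nrd(b)).
\end{equation}
Every Albert algebra containing $H(B,\tau)$ is isomorphic to such an algebra, by an isomorphism which is the identity on $H(B,\tau)$ (\cite[(39.14), (39.18)]{KMRT}). The restriction of its invariant $g_3$ to $K$ is $[B]\cup(\mu)$, up to a sign convention. When $K$ is a field, its invariant $f_3$ is that of the involution $\tau_u=\mathrm{Int}(u)\circ\tau$, and it determines $\tau_u$ up to conjugation (\cite[\S 40 and (19.6)]{KMRT}).

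The next result is due to Parimala, Sridharan and Thakur \cite{PST}. We include the argument, since we need the isomorphism to extend a given one.

\begin{prop}\label{extension}
Let $J$, $J'$ be Albert algebras with the same $f_3$ and $g_3$. Let $H\subset J$ and $H'\subset J'$ be subalgebras which are forms of $M_3^+$. Then every isomorphism $H\to H'$ extends to an isomorphism $J\to J'$.
\end{prop}

\begin{proof}
Identify $H$ and $H'$ with $H(B,\tau)$, and write $J=J(B,\tau,u,\mu)$ and $J'=J(B,\tau,u',\mu')$. For $w\in B^\times$, the map $(h,b)\mapsto (h,bw^{-1})$ allows us to replace $(u,\mu)$ by $(wu\tau(w),\Nrd(w)\mu)$.

We have $u'=\lambda wu\tau(w)$ for some $\lambda\in k^\times$ and $w\in B^\times$. This is clear if $K=k\times k$, and it follows from the equality of the invariants $f_3$ if $K$ is a field. Taking reduced norms shows that $\lambda^3$, and hence $\lambda$, is a norm from $K$. We may thus assume that $u'=u$.

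Then $z=\mu'/\mu$ satisfies $z\bar z=1$ and $[B]\cup(z)=0$. By \cite[Theorem 12.2]{MS}, we have $z\in\Nrd(B^\times)$. By \cite[Proposition 6.1]{Me}, the reduced norms of the elements $w$ with $w\tau_u(w)=1$ are the elements $x/\bar x$ with $x\in\Nrd(B^\times)$. The group of these reduced norms contains $z/\bar z=z^2$ and $\Nrd(z)=z^3$, hence it contains $z$. So there is $w\in B^\times$ with $wu\tau(w)=u$ and $\Nrd(w)\mu=\mu'$.
\end{proof}

The following lemma goes back to Petersson and Racine \cite{PR}.

\begin{lem}\label{cubic}
Let $J$ be an Albert algebra and $M/k$ a cubic field extension such that $J_M$ is reduced. Then $M$ embeds in an isotope of $J$, and $N_{M/k}(M)\subset N(J)$.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the variety of nonzero $x$ with $x^\#=0$. Over $\bk$ it is one orbit of the isometry group of $N$, which is connected of type $E_6$. Since $\mathcal C(M)\neq\emptyset$, the Weil restriction $R_{M/k}(\mathcal C_M)$ is unirational. On this variety, the condition $N(\Tr_{M/k}(x))\neq 0$ defines an open subset. It is nonempty, as one sees over $\bk$ with three orthogonal primitive idempotents. We can therefore choose $x\in\mathcal C(M)$ such that $p=\Tr_{M/k}(x)$ has nonzero norm.

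Put $\iota(a)=\Tr_{M/k}(ax)$ for $a\in M$, and let $x_1,x_2,x_3\in J_{\bk}$ be the conjugates of $x$. Since $N$ and its differential vanish at each $x_i$, we have
$$N(a_1x_1+a_2x_2+a_3x_3)=a_1a_2a_3N(p).$$
In $J\is p_{\bk}$, each $x_i$ thus has trace $1$ and adjoint $0$, so it is idempotent by (\ref{basic}). The sum of the $x_i$ is the unit. Hence $x_i+x_j$ is idempotent for $i\neq j$, and the $x_i$ are orthogonal. It follows that $\iota:M\to J\is p$ is an embedding of algebras. Finally, the element $N(p)^{-1}U_p(\iota(a))$ of $J$ has norm $N_{M/k}(a)$.
\end{proof}

\section{Albert algebras with a common cubic subfield}

\begin{thm}\label{common}
Let $J$, $J'$ be Albert division algebras with the same $f_3$ and $g_3$. Let $E$ be a cubic field embedded in both, with Springer forms $(V,Q)$ and $(V',Q')$. Assume that $Q(v)=Q'(v')$ for some $(v,v')\neq(0,0)$. Then there is an isomorphism $J\to J'$ which is the identity on $E$.
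\end{thm}

\begin{proof}
Let $W=V\oplus V'$, of dimension $48$ over $k$, and let $Z\subset\BP(W)$ be defined by
\begin{equation}\label{system}
Q(v)=Q'(v'),\qquad N(v)=N'(v').
\end{equation}
In a basis of $E$, the first condition consists of three quadratic equations over $k$. By assumption, they satisfy hypothesis (a) of Theorem \ref{descent}.

\medskip

Let $F/k$ be a finite extension of degree prime to $3$, and let $(v,v')$ represent a point of $Z(F)$. Since $J_F$ and $J'_F$ are division algebras and $N(v)=N'(v')$, both $v$ and $v'$ are nonzero. By Lemma \ref{nine}, the subalgebras $H(v)$ and $H(v')$ are forms of $M_3^+$, and the identity of $E_F$ extends to an isomorphism between them. By Proposition \ref{extension}, it extends further to $\varphi:J_F\to J'_F$. We have shown:
\begin{equation}\label{point}
Z(F)\neq\emptyset\ \Longrightarrow\ \text{there is an isomorphism $J_F\to J'_F$ which is the identity on $E_F$.}
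\end{equation}
The map $\varphi$ sends $V_F$ onto $V'_F$, and it preserves the Springer forms and the norms. So the equations (\ref{system}) hold on the graph of $\varphi|_{V_F}$, which has dimension $24$. This is hypothesis (b) of Theorem \ref{descent}.

\medskip

We now show that $Z$ has a closed point of degree prime to $3$. Choose a $k$-subspace $U\subset V'$ of dimension $7$. Let $L=k(\BP(U))$, and let $u_0\in U_L$ represent the generic point. Since $L/k$ is purely transcendental, $J'_L$ is a division algebra. The element $u_0$ is not a scalar, so it generates a cubic extension $M/L$. The algebra $J'_M$ contains $M\otimes_LM$, so it is reduced. Therefore $g_3(J_M)=g_3(J'_M)=0$, and $J_M$ is reduced. By Lemma \ref{cubic}, the element $N'(u_0)=N_{M/L}(u_0)$ belongs to $N(J_L)$.

The hypotheses of Proposition \ref{degree} are thus satisfied with $Y=J$ and $r=6$. For $(a+v,u)\in J\oplus U$, we take as $h_1,\dots,h_6$ the three coordinates of $a$ and the three coordinates of $Q(v)-Q'(u)$. These forms have degree $1$ or $2$, and the subscheme defined in that proposition is contained in $Z$. This gives the required point.

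By Theorem \ref{descent}, we have $Z(k)\neq\emptyset$, and we conclude by (\ref{point}).
\end{proof}

\begin{rem}
The last part of the proof, together with (\ref{point}), gives an isomorphism over some extension of degree prime to $3$. That statement was first obtained by Rost \cite{Ro02}.
\end{rem}

\begin{thm}\label{isotopy}
Two Albert algebras $J$, $J'$ over $k$ are isotopic if and only if they have the same $f_3$ and $g_3$.
\end{thm}

\begin{proof}
By Theorem \ref{known}, we only have to treat two division algebras with the same $f_3$ and $g_3$, and we may replace $J'$ by any isotope. Choose a cubic subfield $E\subset J$. Then $J_E$ is reduced, hence so is $J'_E$. By Lemma \ref{cubic}, we may assume that $E\subset J'$.

Let $d,d'\in E^\times$ be values of the Springer forms $Q$ and $Q'$. By (\ref{table}), the form $Q$ represents $d^\#$ and the form $Q'$ represents $d'^\#$. Put $e=d'/d$. By (\ref{scale}), the Springer form of $J'\is e$ also represents $d^\#$. Theorem \ref{common} gives $J\cong J'\is e$.
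\end{proof}

\section{Classification of Albert algebras by $f_3$, $f_5$ and $g_3$}

It remains to compare two isotopes with the same trace form. We first construct rational families of embeddings of a cubic field.

Let $E\subset H(B,\tau)$ be a cubic field, and let $K$ be the centre of $B$. Consider the $k$-variety and the $k$-group
$$X=\{g\in B^\times\ :\ \tau(g)g\in E\},\qquad \mathrm U=\{g\in B^\times\ :\ \tau(g)g=1\}.$$
The next lemma is a unitary counterpart of the rationality of the threefolds of type $X_{(2,2,2)}$ with a rational point, proved by Kuznetsov and Prokhorov \cite{KP}.

\begin{lem}\label{rational}
The variety $X$ is $k$-rational. For $g_0,g_1\in X(k)$, there is $g(t)\in X(k(t))$, defined at $t=0$ and $t=1$, such that
$$g(i)\in \mathrm U(k)\,g_i\,(E\otimes K)^\times\qquad (i=0,1).$$
\end{lem}

\begin{proof}
Write $B=(E\otimes K)\oplus B_0$, where $B_0$ is the orthogonal complement for the reduced trace. It has dimension $12$ over $k$. We show that the projection $\pi:X\to B_0$ is birational, which can be checked over $\bk$.

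There $B=M_3\times M_3^{\mathrm{op}}$, the involution exchanges the factors, and $E$ consists of diagonal matrices. Thus
$$X_{\bk}=\{(x,y)\in \GL_3\times \GL_3\ :\ yx\text{ is diagonal}\}\cong \GL_3\times\BG_m^3.$$
This variety is irreducible of dimension $12$, and $\pi$ records the off-diagonal entries of $x$ and $y$. The defining equations are
$$y_{ii}x_{ij}+y_{ij}x_{jj}+y_{il}x_{lj}=0\qquad(\{i,j,l\}=\{1,2,3\}).$$
They form a system of six linear equations in the six diagonal entries, whose coefficients involve only the off-diagonal entries. At the point where $x$ is the matrix of a $3$-cycle and $y=x^{-1}$, the matrix of this system is a permutation matrix. It is therefore invertible on a dense open subset of $X_{\bk}$, on which the diagonal entries are rational functions of the others. So $\pi$ is birational.

Let $X^0\subset X$ be a dense open subset on which $\pi$ is an open immersion. Consider the action of $\mathrm U\times R_{E\otimes K/k}\BG_m$ on $X$ by left and right multiplication. Over $\bk$ it is given by $(x,y)\mapsto (uxz_1,z_2yu^{-1})$, with $u\in\GL_3$ and $z_1,z_2$ diagonal, so it is transitive. Since the $k$-points of this group are dense, we can move each $g_i$ into $X^0(k)$. We then join the two images in $B_0$ by a line.
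\end{proof}

\begin{lem}\label{rigid}
Let $J$ be an Albert algebra and $E\subset J$ a cubic field. Let $e(t)\in E\otimes k(t)$ be defined and invertible at $t=0$ and $t=1$. If $J_{k(t)}\is{e(t)}$ and $J_{k(t)}$ have isometric trace forms, then $J\is{e(0)}\cong J\is{e(1)}$.
\end{lem}

\begin{proof}
The algebra $J\is{e(t)}$ is an Albert algebra over an open subset of $\BA^1_k$ containing $0$ and $1$. Let $x$ be a closed point of $\BA^1_k$ outside this subset. Let $O$ be its completed local ring, $\varpi$ a uniformizer and $L$ the fraction field. We show that $J_L\is{e(t)}$ comes from an Albert algebra over $O$.

If $E\otimes L$ is a field, it is unramified over $L$. Then $e(t)=\varpi^me_0$ with $e_0\in (E\otimes O)^\times$, and $J_L\is{e(t)}\cong J_L\is{e_0}$ comes from $(J\otimes O)\is{e_0}$. If $E\otimes L$ is not a field, the norm of $J_L$ is isotropic, so $J_L$ and $J_L\is{e(t)}$ are reduced. By Theorem \ref{known} (2) they are isomorphic, and $J_L$ comes from $J\otimes O$.

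By gluing these lattices, we extend $J\is{e(t)}$ to an Albert algebra over $k[t]$, that is, to an $F_4$-torsor over $\BA^1_k$. By the theorem of Raghunathan and Ramanathan \cite{RR}, in characteristic $0$ every torsor over $\BA^1_k$ under a connected reductive $k$-group comes from $k$. Its fibres at $0$ and $1$ are therefore isomorphic.
\end{proof}

\begin{prop}\label{trace}
Let $J$ be an Albert division algebra and $e\in J$ a nonzero element. If $J$ and $J\is e$ have isometric trace forms, they are isomorphic.
\end{prop}

\begin{proof}
We may assume that $e\notin k$, so that $E=k[e]$ is a cubic field. Let $(V,Q)$ be its Springer form.

\medskip

We first attach a reduced algebra to $J$. By Lemma \ref{nine}, we can write $J=J(A,\sigma,u,\mu)$ with $E\subset H(A,\sigma)$. The element $\mu_0=\Nrd(u^2/\bar\mu)$ satisfies $\mu_0\bar\mu_0=\Nrd(u)$. Put $J^0=J(A,\sigma,u,\mu_0)$. As $\mu_0$ is a reduced norm, $g_3(J^0)$ vanishes over the centre of $A$, hence over $k$. So $J^0$ is reduced.

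The algebras $J$ and $J^0$ have the same underlying space. By (\ref{tits}), the difference of their norms vanishes to order $3$ along $H(A,\sigma)$. Hence the Springer form of $E\subset J^0$ is again $(V,Q)$. By (\ref{basic}), for every extension $L/k$ and every $c\in E_L^\times$,
\begin{equation}\label{same}
J_L\is c\ \text{ and }\ J^0_L\is c\ \text{ have the same trace form.}
\end{equation}
By the hypothesis, (\ref{same}) and Theorem \ref{known} (2), there is an isomorphism $\chi:J^0\is e\to J^0$. Define an embedding $\iota:E\to J^0$ by $\iota(a)=\chi(ae)$. By (\ref{scale}), its Springer form satisfies $Q_\iota\simeq Q/e^\#$.

\medskip

We next put $E$ and $\iota(E)$ in a common subalgebra of dimension $9$. Let $\theta$ generate $E$. Consider the regular function on $\Aut(J^0)$ which sends $\alpha$ to $D(v)$, where $v$ is the $V$-component of $\alpha(\iota(\theta))$. Over $\bk$, the automorphism group is transitive on ordered triples of orthogonal primitive idempotents. So the orbit of $\iota(\theta)$ contains the companion matrix $y\in M_3^+$ of the minimal polynomial of $\theta$, with $E$ identified with the diagonal matrices. This matrix has $y_{12}=0$ and $y_{21}y_{32}y_{13}\neq0$. By (\ref{matrix}), our function is not identically zero.

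After composing $\chi$ with a $k$-automorphism of $J^0$, we may thus assume that $\iota(\theta)=a+v$ with $D(v)\neq 0$. By Lemma \ref{nine}, the fields $E$ and $\iota(E)$ then lie in the subalgebra $H=H(v)$ of $J^0$. Write $H=H(B,\tau)$, let $K$ be the centre of $B$, and let $X$ be as in Lemma \ref{rational}. By the Skolem--Noether theorem, there is $g_1\in B^\times$ with $\iota(a)=g_1ag_1^{-1}$ for $a\in E$. Applying $\tau$, we see that $\tau(g_1)g_1$ commutes with $E$. It is therefore a symmetric element of $E\otimes K$, and $g_1\in X(k)$. We also put $g_0=1$.

\medskip

For an extension $L/k$ and $g\in X(L)$, put $e_g=(\tau(g)g)^{-1}\in E_L^\times$. The map $h\mapsto gh\tau(g)$ multiplies the norm of $H_L$ by a constant and sends $e_g$ to $1$. It is thus an isomorphism $H_L\is{e_g}\to H_L$, and it sends $ae_g$ to $gag^{-1}$ for $a\in E_L$. By Theorem \ref{known} (4) and Proposition \ref{extension}, it extends to an isomorphism
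\begin{equation}\label{family}
J^0_L\is{e_g}\cong J^0_L.
\end{equation}
In particular, the Springer form of the embedding $a\mapsto gag^{-1}$ is equivalent to $Q/e_g^\#$.

Left multiplication of $g$ by $\mathrm U(k)$ does not change $e_g$, and right multiplication by $(E\otimes K)^\times$ does not change the embedding. Take $g(t)$ as in Lemma \ref{rational}, and put $e(t)=e_{g(t)}$. We obtain
$$Q/e(0)^\#\simeq Q,\qquad Q/e(1)^\#\simeq Q_\iota\simeq Q/e^\#.$$

We now return to $J$. By (\ref{scale}), Theorem \ref{known} (4) and Theorem \ref{common}, these two equivalences give
$$J\is{e(0)}\cong J,\qquad J\is{e(1)}\cong J\is e.$$
By (\ref{same}) and (\ref{family}) with $L=k(t)$, the algebras $J_{k(t)}\is{e(t)}$ and $J_{k(t)}$ have isometric trace forms. Lemma \ref{rigid} then gives $J\is{e(0)}\cong J\is{e(1)}$.
\end{proof}

\begin{thm}\label{classif}
Two Albert algebras $J$, $J'$ over $k$ with the same invariants $f_3$, $f_5$ and $g_3$ are isomorphic.
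\end{thm}

\begin{proof}
By Theorem \ref{known}, their trace forms are isometric, and we may assume that they are division algebras. By Theorem \ref{isotopy}, we have $J'\cong J\is e$ for some $e$. We conclude by Proposition \ref{trace}.
\end{proof}

\begin{thm}\label{inj}
Let $G$ be a $k$-group of type $F_4$, or a simply connected $k$-group of inner type $E_6$ with trivial Tits algebras. Let $k_i/k$ be finite extensions whose degrees have greatest common divisor $1$. Then $H^1(k,G)\to\prod_iH^1(k_i,G)$ is injective.
\end{thm}

\begin{proof}
The group $G$ is the twist of the split simply connected group $G_0$ by a cocycle with values in $G_0$. By twisting, we may assume that $G=G_0$. By restriction and corestriction, two Galois cohomology classes with abelian coefficients which agree over all the $k_i$ are equal. The case of $F_4$ thus follows from Theorem \ref{classif}.

For $E_6$, the set $H^1(k,G)$ classifies the $k$-forms of the norm of the split Albert algebra. These are the cubic forms $\lambda N_J$, where $\lambda\in k^\times$ and $N_J$ is the norm of an Albert algebra $J$ (see \cite[\S 3]{Ga}). Suppose that $\lambda N_J$ and $\lambda'N_{J'}$ are isomorphic over each $k_i$. Then $J$ and $J'$ are isotopic over each $k_i$, so they have the same $f_3$ and $g_3$ over $k$. By Theorem \ref{isotopy}, their norms are similar. Writing $N=N_J$, we are reduced to showing that if $\lambda N\cong N$ over each $k_i$, then $\lambda N\cong N$ over $k$.

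Over any extension of $k$, every nonzero value $N(p)$ is a similarity factor of $N$, namely that of $N(p)^{-1}U_p^2$. If $J$ is reduced, $N$ is surjective and we are done. Suppose that $J$ is a division algebra. We apply Theorem \ref{descent} with $W=J\oplus J$, $c=0$ and $f(x,y)=\lambda N(x)-N(y)$. Over an extension $F$ of degree prime to $3$, a nontrivial zero of $f$ expresses $\lambda$ as a quotient of two nonzero values of $N$. So there is a similarity of $N_F$ with factor $\lambda$, and $f$ vanishes on its graph. This is hypothesis (b). Since some $k_i$ has degree prime to $3$, the form $f$ has a nontrivial zero over $k$, and $\lambda$ is a similarity factor over $k$.
\end{proof}

For a central simple $k$-algebra $A$ of degree $3$ and $\lambda\in k^\times$, let $J(A,\lambda)$ be the first Tits construction. This is the case $K=k\times k$ of (\ref{tits}). It contains the Jordan algebra $A^+$, and it has $f_3=f_5=0$.

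\begin{cor}
Let $A$, $A'$ be central simple $k$-algebras of degree $3$.

(1) One has $J(A,\lambda)\cong J(A',\lambda')$ if and only if $[A]\cup(\lambda)=[A']\cup(\lambda')$.

(2) An Albert algebra $J$ contains $A^+$ if and only if $f_3(J)=0$ and $g_3(J)\in [A]\cup H^1(k,\mu_3)$.
\end{cor}

\begin{proof}
The Albert algebras containing $A^+$ are the $J(A,\lambda)$, and $f_5$ is always a multiple of $f_3$. Both statements thus follow from Theorem \ref{classif}.
\end{proof}

\begin{cor}
Let $k$ be the function field of a curve over a $p$-adic field. Two Albert algebras over $k$ which are isomorphic over the completion $k_v$ for every discrete valuation $v$ of $k$ are isomorphic.
\end{cor}

\begin{proof}
The field $k$ has cohomological dimension $3$, so $f_5=0$. By Kato \cite[Proposition 5.2]{Ka}, the map $H^3(k,\BQ/\BZ(2))\to\prod_vH^3(k_v,\BQ/\BZ(2))$ is injective. So the two algebras have the same $f_3$ and $g_3$, and Theorem \ref{classif} applies.
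\end{proof}

\section{Appendix: fields of positive characteristic}

In this section $k$ has characteristic $p>0$. Albert algebras are still classified by $H^1(k,F_4)$. The invariants $f_3$ and $g_3$ are the primary components of the Rost invariant, with values in Kato's groups for the $p$-primary part \cite{GMS}. The invariant $f_5$ is also defined for every $p$, and $f_3$, $f_5$ classify reduced Albert algebras. Every Albert algebra becomes reduced over a separable extension of degree $1$ or $3$. For these facts, see \cite{Pe04} and \cite{GPR}.

Let $O$ be a Cohen ring of $k$, that is, a complete discrete valuation ring with uniformizer $p$ and residue field $k$. Its fraction field $L$ has characteristic $0$. Let $G$ be a split simply connected simple group. By Hensel's lemma, $H^1(O,G)\to H^1(k,G)$ is bijective, and we obtain a lifting map
$$\ell:H^1(k,G)\longrightarrow H^1(L,G).$$
This map is injective, by the Grothendieck--Serre conjecture for discrete valuation rings (Bruhat--Tits, Nisnevich; see \cite{Guo}). By a theorem of Gille \cite[Th\'eor\`eme 2]{Gi}, two classes with the same Rost invariant have lifts with the same Rost invariant.

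\begin{thm}\label{charp}
Theorems \ref{classif} and \ref{inj} hold over $k$.
\end{thm}

\begin{proof}
Let $k'/k$ be a finite extension. By lifting the minimal polynomials in a tower of simple extensions, we obtain a complete discrete valuation ring $O'\supset O$ with residue field $k'$, whose fraction field $L'$ has degree $[k':k]$ over $L$. If $\xi,\xi'\in H^1(k,G)$ agree over $k'$, then $\ell(\xi)$ and $\ell(\xi')$ agree over $L'$, by Hensel's lemma.

For Theorem \ref{inj}, we may again assume that $G$ is split. If $\xi$ and $\xi'$ agree over each $k_i$, their lifts agree over extensions of $L$ of the same degrees. So $\ell(\xi)=\ell(\xi')$, and $\xi=\xi'$.

For Theorem \ref{classif}, let $J$, $J'$ have the same three invariants. Their lifts have the same Rost invariant, hence the same $f_3$ and $g_3$. Over an extension of $k$ of odd degree, $J$ and $J'$ become reduced, hence isomorphic. Their lifts are thus isomorphic over an extension of $L$ of odd degree, and so they have the same $f_5$. The lifts are therefore isomorphic over $L$, and $J\cong J'$ by the injectivity of $\ell$.
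\end{proof}

\end{document}
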